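\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\KK}{\mathcal{K}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\res}{res}

\begin{document}

\title{Formality in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every complement of a complex hyperplane arrangement is formal over $\Q$. We determine which ones are formal over $\Z$, or over a field of characteristic $p$. The answer does not depend on $p$: the connected flats must be subtrees of a tree on the set of hyperplanes, and the complement then has the homotopy type of a subcomplex of a torus. In particular, the configuration space of four or more points in the plane is formal at no prime. The same obstruction gives a smooth projective threefold that is formal at no prime. It also shows that the mod $p$ Galois cochains of a function field of dimension at least two, over an algebraically closed field of characteristic different from $p$, are never formal.
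\end{abstract}

\maketitle

\section{Introduction}

We study the higher multiplications on the cohomology of an algebraic variety, when the coefficients are the integers or a field of positive characteristic.

Berrick and Davydov \cite{BD} showed that the first of these multiplications, a Hochschild class $[\theta(B)]$ generalizing the triple Massey product, determines the Gysin extension of every oriented sphere bundle over $B$. The class vanishes when $B$ is formal. Over $\Q$ there are many formal spaces, notably compact K\"ahler manifolds \cite{DGMS} and complements of hyperplane arrangements \cite{Br}. Over $\Z$, the one base treated in \cite{BD} is the torus. This raises the question of which rationally formal spaces remain formal over $\Z$ or $\F_p$.

Only partial answers have been available. Non-zero Massey products mod $p$ were found by Ekedahl \cite{Ek} on projective varieties, and by Matei \cite{Ma} on arrangement complements. In both cases the space depends on $p$. Salvatore \cite{Sa} proved that the configuration space of $n\geq4$ points in the plane is not formal over $\F_2$, leaving the odd primes open. In the other direction, Cirici and Horel \cite{CH} used weights to prove formality up to an order that grows with $p$. All this is consistent with a given variety having only finitely many bad primes. We show that every prime can be bad, and for arrangements we answer the question completely.

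Let $\ell_i$, $i\in E\neq\emptyset$, be finitely many pairwise non-proportional non-zero linear forms on $\C^{d+1}$. They define hyperplanes $H_i\subset\PP^d$ with complement $M$. (Affine arrangements are included, by adding the hyperplane at infinity.) A non-empty subset $F\subseteq E$ is a \emph{flat} if it contains every $i$ for which $\ell_i$ lies in the span of $F$. A flat is \emph{connected} if it cannot be divided into two non-empty parts whose spans meet in zero. A \emph{toric complex} is a union of coordinate subtori of $(S^1)^n$.

\begin{theorem}\label{main}
The following conditions on the complement $M$ are equivalent.
\begin{enumerate}
\item[(a)] $M$ is formal over some field of positive characteristic.
\item[(b)] $M$ is formal over every commutative ring.
\item[(c)] The class $[\theta(M)]$ with integer coefficients vanishes.
\item[(d)] There is a tree with vertex set $E$ in which every connected flat is the vertex set of a subtree.
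\item[(e)] $M$ is homotopy equivalent to a toric complex.
\end{enumerate}
If they fail, then over a field of characteristic $p$ no minimal $A_\infty$-model of $M$ has $m_3=\dots=m_{p+1}=0$.
\end{theorem}

So among arrangement complements, the torus of \cite{BD} and its subcomplexes account for all the integral formality there is. The theorem settles the remaining cases of Salvatore's problem.

\begin{corollary}\label{conf}
Let $p$ be any prime. The space of ordered configurations of $n$ points in the plane is formal over $\F_p$ if and only if $n\leq3$.
\end{corollary}

The obstruction behind Theorem \ref{main} is a general one, and we give two further applications. The first concerns the theorem of \cite{DGMS}.

\begin{theorem}\label{kahler}
There is a smooth projective threefold, with torsion-free integral cohomology, that is not formal over any field of positive characteristic.
\end{theorem}

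The second concerns Galois cohomology. Hopkins and Wickelgren \cite{HW} asked whether the mod $2$ cochains of an absolute Galois group are formal. Positselski \cite{Po} asked the same mod $p$, for fields containing all $p$-power roots of unity. Merkurjev and Scavia \cite{MS} answered his question negatively, by constructing special fields on which a fourfold Massey product is not defined. It turns out that $\C(x,y)$ is already a counterexample, at every prime.

\begin{theorem}\label{galois}
Let $\KK$ be a finitely generated extension of an algebraically closed field $\kappa$, and let $p\neq\operatorname{char}\kappa$ be a prime. The algebra of continuous $\F_p$-valued cochains of the absolute Galois group of $\KK$ is formal if and only if $\operatorname{trdeg}_\kappa\KK\leq1$.
\end{theorem}

Here is the idea. Formality identifies the formal neighbourhood of $1$ in the character torus with that of $0$ in $H^1$, compatibly with twisted cohomology. In characteristic zero this identification is the logarithm, and it underlies the tangent cone theorem of Dimca, Papadima and Suciu \cite{DPS}, which builds on Goldman and Millson \cite{GM}. We twist on the left and on the right by two different characters (Section \ref{twist}). This shows that the identification must straighten all the cosets of certain subtori, and not only the subtori themselves. Three dependent families of cosets remember the group law, and in characteristic $p$ the multiplicative and additive laws differ in degree $p$ (Section \ref{logs}).

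The implication (d)$\Rightarrow$(e) of Theorem \ref{main} is proved geometrically in Section \ref{arr}. It extends Hattori's theorem on generic arrangements \cite{Ha}. For lines, condition (d) is the one under which Fan \cite{Fa} showed the fundamental group to be a product of free groups.

\section{Higher multiplications and twisted coefficients}\label{twist}

\subsection{Formality and the canonical class}

A dg-algebra $C$ is \emph{formal} if a chain of quasi-isomorphisms links it to its cohomology $H$. Over a field, $H$ carries a minimal $A_\infty$-structure $m_2,m_3,\dots$, where $m_n$ has $n$ arguments, and there is an $A_\infty$-morphism $g=(g_n)\colon C\to H$ with $g_1$ inducing the identity \cite{Ka,Ke}. We call $C$ \emph{$A_n$-formal} if the structure can be chosen with $m_3=\dots=m_n=0$. If $C$ is formal, all the $m_n$ with $n\geq3$ can be taken to vanish. We apply these terms to a space through its cochain algebra.

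Up to sign, $m_3$ is the cocycle $\theta$ of \cite{BD}, so $A_3$-formality means that $[\theta]=0$. For a finite complex with free homology, $\theta$ is defined over $\Z$ by linear sections that can be reduced mod $p$. Hence the vanishing of the integral class implies $A_3$-formality over $\F_p$.

For a simplicial complex $\Delta$, write $T_\Delta=\bigcup_{\sigma\in\Delta}(S^1)^\sigma$. The following is well known (compare \cite{PR}).

\begin{proposition}\label{toric}
The toric complex $T_\Delta$ is formal over every commutative ring.
\end{proposition}

\begin{proof}
Model $S^1$ by the simplicial set with one vertex and one non-degenerate edge. Its normalized cochain algebra is $\Lambda(x)$. The dual of the shuffle map is a multiplicative quasi-isomorphism $C^*((S^1)^\sigma)\to\Lambda(x_i:i\in\sigma)$, natural in $\sigma$. The limit over $\sigma\in\Delta$ is a map from $C^*(T_\Delta)$ to an algebra with zero differential. It is a quasi-isomorphism by Mayer--Vietoris induction.
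\end{proof}

\subsection{A logarithm for characters}

Fix a field $k$ of characteristic $p>0$. A \emph{test ring} is a commutative local $k$-algebra $(R,\m)$ with $\m^{p+1}=0$. Its residue field $K$ may be any extension of $k$.

Let $X$ be either a connected finite complex, modelled by a finite simplicial set with one vertex, or the classifying space of a profinite group. Let $\pi$ be its fundamental group, $C$ its algebra of normalized $k$-valued cochains, and $H=H^*(C)$. In the profinite case, cochains and characters are locally constant. A character $\chi\colon\pi\to1+\m$ defines a local system $R_\chi$. We say that $z\in H\otimes K$ \emph{extends along} $\chi$ if it lies in the image of $H^*(X;R_\chi)\to H^*(X;K)$.

\begin{proposition}\label{log}
Suppose that $C$ is $A_{p+1}$-formal. Then there are maps
\[
\lambda\colon\Hom(\pi,1+\m)\to H^1\otimes\m,
\]
natural in the test ring, with the following properties.
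\begin{enumerate}
\item[(i)] If $\m^2=0$, then $\lambda\chi$ is the class of the cocycle $\chi-1$.
\item[(ii)] If $z$ extends along $\chi'/\chi$, then there is $\tilde z\in H\otimes R$, reducing to $z$, such that
\[
(\lambda\chi'-\lambda\chi)\cdot\tilde z=0.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Regard $\alpha=\chi-1$ and $\alpha'=\chi'-1$ as elements of $C^1\otimes\m$. Multiplicativity of $\chi$ says that $d\alpha+\alpha^2=0$, and likewise for $\alpha'$. So
\[
Dx=dx+\alpha'x-(-1)^{|x|}x\alpha
\]
is a differential on $C\otimes R$. Divide the value of a cochain on each simplex by the value of $\chi$ on the edge from the first vertex to the last. This operation is the identity mod $\m$, and it turns $(C\otimes R,D)$ into the cochain complex with coefficients in $R_{\chi'/\chi}$.

Choose $g\colon C\to H$ with $m_3=\dots=m_{p+1}=0$, and put
\[
\lambda\chi=\sum_{n\geq1}g_n(\alpha,\dots,\alpha).
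\]
This is a finite sum, and (i) is clear. Write $a=\lambda\chi$ and $a'=\lambda\chi'$. With the sign conventions of the bar construction, define
\[
Gx=\sum_{i,j\geq0}g_{i+j+1}(\alpha'^{\otimes i}\otimes x\otimes\alpha^{\otimes j}),\qquad
D'y=\sum_{i,j\geq0}m_{i+j+1}(a'^{\otimes i}\otimes y\otimes a^{\otimes j}).
\]
Summing the identities of an $A_\infty$-morphism over the inputs $\alpha'^{\otimes i}\otimes x\otimes\alpha^{\otimes j}$ gives $GD=\pm D'G$.

In $D'$, the terms with $2\leq i+j\leq p$ vanish by hypothesis, and those with $i+j>p$ vanish because $\m^{p+1}=0$. Since $H$ is graded commutative, $D'y=\pm(a'-a)y$. Finally $G\equiv g_1$ mod $\m$. So we may take for $\tilde z$ the image under $G$ of a $D$-cocycle that extends $z$.
\end{proof}

\section{Linearization of cosets}\label{logs}

Let $\Gamma$ be a free abelian group of finite rank. A \emph{logarithm} on $\Gamma$ is a map
\[
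\lambda\colon\Hom(\Gamma,1+\m)\to\Hom(\Gamma,\m),
\]
natural in the test ring and equal to $\chi\mapsto\chi-1$ when $\m^2=0$. Thus Proposition \ref{log} gives a logarithm on $H_1(X;\Z)$ whenever this group is free of finite rank.

Both functors are represented by
\[
P(\Gamma)=\Sym(\Gamma\otimes k)/\Sym^{>p}(\Gamma\otimes k),
\]
and $\lambda$ is an isomorphism on tangent spaces. So it has an inverse $a\mapsto\chi_a$. We have $\chi_a(u)=\psi(u)(a)$ for a homomorphism
\[
\psi\colon\Gamma\to P(\Gamma)^\times,\qquad\psi(u)=1+u+(\text{terms of degree}\geq2).
\]
We say that $\lambda$ \emph{respects} a direct summand $N\subseteq\Gamma$ if $\psi(N)\subseteq P(N)$.

\begin{lemma}\label{respect}
Suppose that $\lambda\chi'-\lambda\chi$ vanishes on $N$ whenever $\chi'/\chi$ is trivial on $N$. Then $\lambda$ respects $N$.
\end{lemma}

\begin{proof}
The restriction of $\lambda\chi$ to $N$ depends only on that of $\chi$, so $\lambda$ induces a logarithm on $N$. This logarithm is invertible. Hence the restriction of $\chi_a$ to $N$ depends only on that of $a$.
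\end{proof}

Any basis of $\Gamma$ gives a logarithm that respects all the coordinate summands: put $\lambda\chi=\chi-1$ on the basis. Modulo $p$, no other configuration can occur.

\begin{theorem}\label{dist}
If a logarithm on $\Gamma$ respects $N_1,\dots,N_s$, then the subspaces $N_i/pN_i$ of $\Gamma/p\Gamma$ generate a distributive lattice under sum and intersection.
\end{theorem}

\begin{proof}
For $u\in\Gamma$, let $\omega(u)$ be the part of the $1$-form $d\psi(u)/\psi(u)$ whose coefficients have degree $p-1$. It is well defined although $\psi(u)$ is known only up to degree $p$. The map $\omega$ is additive, so it factors through $\Gamma/p\Gamma$.

We claim that
\begin{equation}\label{cartier}
\omega(u)=u^{p-1}du+(\text{an exact form}).
\end{equation}
Write $\psi(u)=(1+u)(1+w)$, with $w$ of order at least $2$. The first factor contributes $u^{p-1}du$. The second contributes $\sum_i(-w)^i\,dw$. Here the terms with $i\leq p-2$ are exact, and the others have coefficients of degree at least $2p-1$. This proves \eqref{cartier}. Note that $x^{p-1}dx$ is not exact when $x$ is a non-zero linear form: take $x$ as a coordinate.

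Call a subspace $W\subseteq\Gamma/p\Gamma$ \emph{stable} if
\[
\omega(W)\subseteq\Sym^{p-1}(W\otimes k)\otimes d(W\otimes k).
\]
The subspaces $N_i/pN_i$ are stable. Sums and intersections of stable subspaces are stable.

Suppose that the lattice is not distributive. Being modular, it then contains a diamond: there are stable subspaces $W_1,W_2,W_3$ with equal pairwise sums and with equal pairwise intersections $W_0\neq W_3$. Set the variables in $W_0$ equal to zero. Then $W_3/W_0$ is the graph of an isomorphism $W_1/W_0\cong W_2/W_0$. So these three quotients have bases $(x_i+y_i)$, $(x_i)$ and $(y_i)$ respectively, with all the $x_i,y_i$ independent.

Take $u_3\in W_3\setminus W_0$ and write $u_3=u_1+u_2$ with $u_1\in W_1$ and $u_2\in W_2$. The equation $\omega(u_3)=\omega(u_1)+\omega(u_2)$ becomes
\[
\sum_if_i(x+y)\,(dx_i+dy_i)=\sum_if_i'(x)\,dx_i+\sum_if_i''(y)\,dy_i.
\]
The coefficient of $dx_i$ shows that $f_i(x+y)$ is independent of $y$. As $f_i$ is homogeneous of degree $p-1>0$, it is zero. Thus $\omega(u_3)$ vanishes modulo $W_0$, while $u_3$ does not. This contradicts \eqref{cartier}.
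\end{proof}

\section{Cohomology of an arrangement complement}\label{arr}

We use standard facts from \cite{OT}. The complement of a non-empty arrangement in $\PP^d$ has free homology and the homotopy type of a finite complex of dimension at most $d$. Taking residues identifies $H^1(M)$ with the vectors $(b_i)_{i\in E}$ of sum zero. If $U$ is obtained from a complement $U'$ by removing one more hyperplane $H$, and $U''=H\cap U'$, then the Gysin sequence of $U''\subset U'$ breaks into short exact sequences of $H^*(U')$-modules
\begin{equation}\label{gysin}
0\to H^*(U')\to H^*(U)\xrightarrow{\ \res\ }H^{*-1}(U'')\to0.
\end{equation}

For $F\subseteq E$, let $L_F\subseteq H^1(M;\F_p)$ consist of the vectors supported on $F$. For a flat $F$ whose span has dimension $d_F+1$, the forms in $F$ define an arrangement in $\PP^{d_F}$, with complement $M_F$, and a projection $q\colon M\to M_F$. Then $L_F=q^*H^1(M_F;\F_p)$. Let $N_F$ be the kernel of $q_*$ on $\Gamma=H_1(M;\Z)$. It is a direct summand, and $L_F$ is the annihilator of $N_F/pN_F$.

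\subsection{Multiplication by a generic class}

Let $K\supseteq\F_p$ be a field. A vector with coordinates in $K$ is \emph{generic} if these are algebraically independent over $\F_p$. For $c\in H^1(U;K)$, write $h^i(U,c)$ for the cohomology of $H^*(U;K)$ under multiplication by $c$. An arrangement is \emph{essential} if its hyperplanes have empty intersection. The next lemma is a variant of Yuzvinsky's vanishing theorem \cite{Yu}.

\begin{lemma}\label{vanish}
Let $U\subseteq V\subset\PP^d$ be arrangement complements, with $V$ essential, and let $c\in H^1(V;K)$ be generic. Then $h^i(U,c)=0$ for $i<d$, and $h^d(V,c)\to h^d(U,c)$ is injective.
\end{lemma}

\begin{proof}
We prove the vanishing for all $d$, by induction on the number of hyperplanes of $U$. There is nothing to prove if $d=0$. Vanishing is an open condition on $c$, so we may replace $V$ by the complement of $d+1$ independent hyperplanes among its own. If now $U=V$, then $H^*(U)$ is an exterior algebra and $c\neq0$, so the complex is exact.

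Otherwise, apply \eqref{gysin} to a hyperplane $H$ of $U$ that is not one of $V$. The arrangement induced by $V$ in $H$ is essential. The map $H^1(V)\to H^1(V\cap H)$ is onto, so $c$ restricts to a generic class. By induction $h^i(U',c)$ and $h^{i-1}(U'',c)$ vanish for $i<d$. Hence so does $h^i(U,c)$.

For injectivity, pass from the original $V$ to $U$ by removing one hyperplane at a time. At each step the kernel on $h^d$ is a quotient of $h^{d-2}(U'',c)=0$.
\end{proof}

\begin{lemma}\label{trans}
Let $F$ be a connected flat with at least two elements, and let $c\in L_F\otimes K$ be generic. There is $\beta\in H^{d_F}(M_F;K)$ such that
\[
b\cdot q^*\beta\notin c\cdot H^*(M;K)\quad\text{for every }b\in H^1(M;K)\text{ outside }L_F\otimes K.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{vanish}, the dimension of $h^{d_F}(M_F,c)$ is the absolute value of the Euler characteristic of $M_F$. This is Crapo's invariant of $F$, which is non-zero because $F$ is connected \cite{Cr}. Choose $\beta$ with non-zero class in $h^{d_F}(M_F,c)$.

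Suppose that $b\cdot q^*\beta=cy$, where $b_j\neq0$ for some $j\notin F$. Put $M^j=H_j\setminus\bigcup_{i\neq j}H_i$. The map $q$, and hence the classes $c$ and $q^*\beta$, extend over $M^j$. Taking residues along $H_j$ gives
\begin{equation}\label{resid}
b_j\,q^*\beta=\pm c\cdot\res(y)\quad\text{in }H^*(M^j;K).
\end{equation}

Let $F'$ be the flat spanned by $F$ and $j$, and let $Z\subset\C^{d+1}$ be the common kernel of its forms. The map $q$ identifies the projectivization of $\ker\ell_j/Z$ with $\PP^{d_F}$. So the forms in $F'\setminus\{j\}$ define an arrangement in $\PP^{d_F}$, with complement $U\subseteq M_F$, and $q(M^j)\subseteq U$.

The map $q\colon M^j\to U$ has a section. To see this, choose $x\in Z$ at which no form outside $F'$ vanishes. Since $U$ lies in an affine chart, its points $u$ have continuous lifts $w(u)\in\ker\ell_j$. Send $u$ to $[x+\varepsilon(u)w(u)]$, for a sufficiently small continuous function $\varepsilon>0$.

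Pulling \eqref{resid} back along the section shows that $\beta$ vanishes in $h^{d_F}(U,c)$. This contradicts Lemma \ref{vanish}.
\end{proof}

\subsection{From formality to a tree}

\begin{proposition}\label{obst}
If $M$ is $A_{p+1}$-formal over a field $k$ of characteristic $p$, then condition \textup{(d)} of Theorem \ref{main} holds.
\end{proposition}

\begin{proof}
\emph{Step 1: the logarithm of Proposition \ref{log} respects $N_F$, for every connected flat $F$.}
We may assume that $F$ has at least two elements. Extend a basis $(x_i)$ of $N_F$ by elements $(y_i)$ to a basis of $\Gamma$. These are coordinates on $H^1(M)$, in which $L_F$ is given by $x=0$.

Suppose that some $\psi(x_i)$ involves $y$, and let $j$ be the least degree in which this happens. Then $2\leq j\leq p$, and
\[
\psi(x_i)=1+P_i(x)+Q_i(x,y)+(\text{terms of degree}>j).
\]
Here $P_i=x_i+(\text{higher terms})$, and the $Q_i$ are homogeneous of degree $j$, not all zero, with $Q_i(x,0)=0$.

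Let $K=k(\xi,\eta)$, where $\xi$ and $\eta$ are tuples of indeterminates, and let $R=K[t]/(t^{j+1})$. In the coordinates $(x,y)$ put
\[
c=(0,\eta),\qquad b=(-Q(\xi,\eta),0),\qquad a=(t\xi,0),\qquad a'=a+tc+t^jb.
\]
Then $c$ is generic in $L_F\otimes K$, and $b\notin L_F\otimes K$. Substitution gives $\psi(x_i)(a')=\psi(x_i)(a)$ for all $i$. So $\chi_{a'}/\chi_a$ is trivial on $N_F$, which means that it is pulled back from $M_F$.

Take $\beta$ as in Lemma \ref{trans}. It extends along every character of $M_F$, because $M_F$ has no cohomology above degree $d_F$ with any local coefficients. Hence $q^*\beta$ extends along $\chi_{a'}/\chi_a$. Proposition \ref{log} now gives $\tilde z=\sum z_it^i$ with $z_0=q^*\beta$ and $(tc+t^jb)\tilde z=0$. The coefficient of $t^j$ is
\[
cz_{j-1}+b\cdot q^*\beta=0,
\]
which contradicts Lemma \ref{trans}.

\emph{Step 2: construction of the tree.}
By Theorem \ref{dist} and duality, the subspaces $L_F$, for connected flats $F$, generate a distributive lattice. Therefore $L_E=H^1(M;\F_p)$ has a basis such that each of them is spanned by a subset of it \cite[Chapter 1, Proposition 7.1]{PP}.

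Let $\mathcal F$ consist of $E$ and the non-empty intersections of connected flats. Since $L_{F\cap F'}=L_F\cap L_{F'}$, every $L_G$ with $G\in\mathcal F$ is spanned by basis vectors, and each basis vector lies in $L_G$ for a smallest $G\in\mathcal F$. Let $L_G^-$ be the sum of the $L_{G'}$ over all $G'\in\mathcal F$ with $G'\subsetneq G$. Counting basis vectors gives
\[
\sum_{G\in\mathcal F}\dim L_G/L_G^-=|E|-1.
\]

For each $G$, choose a basis of $L_G/L_G^-$ consisting of differences $e_i-e_j$ of standard basis vectors, with $i,j\in G$, and draw the corresponding edges $ij$. By induction on $G$, the differences chosen for members of $\mathcal F$ contained in $G$ span $L_G$. So their edges connect $G$. In particular we have a connected graph on $E$ with $|E|-1$ edges. It is a tree, and each $G$ is the vertex set of a subtree.
\end{proof}

\subsection{From a tree to a toric complex}

We need a homotopy colimit. Let $J$ be a finite set, and let $S\mapsto Y_S$ be a contravariant functor from subsets of $J$ to spaces. Form
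\[
|Y|=\Bigl(\coprod_{S\subseteq J}Y_S\times[0,1]^S\Bigr)\Big/\sim,
\]
where a point whose $i$th coordinate is $0$ or $1$ is identified with its image in $Y_{S\setminus i}\times[0,1]^{S\setminus i}$. This construction has three properties.
\begin{itemize}
\item It preserves objectwise weak equivalences, as one sees by filtering by the size of $S$.
\item If $Y_S$ is a point for $S$ in a simplicial complex $\Delta$, and is empty otherwise, then $|Y|=T_\Delta$.
\item For $j\in J$ we have $|Y|=|Y'|$, where $Y'$ is indexed by subsets of $J\setminus j$ and
\begin{equation}\label{handle}
Y'_S=Y_S\cup\bigl(Y_{S\cup j}\times[0,1]\bigr),
\end{equation}
with both ends of the cylinder attached by the structure map.
\end{itemize}

\begin{proposition}\label{tree}
If condition \textup{(d)} of Theorem \ref{main} holds, then $M$ is homotopy equivalent to a toric complex.
\end{proposition}

\begin{proof}
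Choose a root, and label $E=\{0,1,\dots,n\}$ so that the root is $0$ and each $j>0$ has its parent $j'<j$. Put
\[
M_j=\PP^d\setminus\bigcup_{i\leq j}H_i,\qquad H_S=\bigcap_{i\in S}H_i.
\]
Define simplicial complexes $\Delta_j$ on $\{j+1,\dots,n\}$ by $\Delta_n=\{\emptyset\}$ and
\[
\Delta_{j-1}=\Delta_j\cup\{S\cup j: S\in\Delta_j,\ H_S\cap H_j\cap M_{j-1}\neq\emptyset\}.
\]
Let $Y^j_S=H_S\cap M_j$ for $S\in\Delta_j$, and $Y^j_S=\emptyset$ otherwise. By descending induction on $j$, the space $Y^j_S$ is non-empty for $S\in\Delta_j$.

We have $|Y^n|=M$. Each non-empty $Y^0_S$ is an affine space, so $|Y^0|\simeq T_{\Delta_0}$. It remains to show that $|Y^j|\simeq|Y^{j-1}|$.

For $S\in\Delta_j$, consider the function
\[
f=\ell_j/\ell_{j'}\colon Y^{j-1}_S\to\C.
\]
Then $f^{-1}(\C\setminus0)=Y^j_S$ and $f^{-1}(0)=Y^{j-1}_{S\cup j}$.

\emph{Claim: $f$ is a locally trivial fibration, possibly with empty fibre, over the complement of a finite set $\Sigma$ with $0\notin\Sigma$.}

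For $I\subseteq\{0,\dots,j-1\}$, consider the rank of the forms indexed by $S\cup I$ together with $\ell_j-t\ell_{j'}$. It drops for at most one value of $t$. Let $\Sigma$ be the set of these values, over all $I$ and all $S\in\Delta_j$.

A drop at $t=0$ would mean that the span of $S\cup I$ contains $\ell_j$ but not $\ell_{j'}$. In that case there is a minimal dependent set $C$ with $j\in C\subseteq S\cup I\cup j$. The flat spanned by $C$ is connected, and contains $j$ but not $j'$. Being a subtree, it consists of $j$ and descendants of $j$, so it is disjoint from $I$. Thus $\ell_j$ lies in the span of $S$, contradicting $H_S\cap M_j\neq\emptyset$. Hence $0\notin\Sigma$.

Over $\C\setminus\Sigma$, the spaces $H_S\cap\{\ell_j=t\ell_{j'}\}$ form a projective bundle, and their intersections with each $H_I$ form a subbundle. By Thom's first isotopy lemma, as in Randell's theorem \cite{Ra}, the complement of the $H_i$ with $i<j$ is locally trivial over $\C\setminus\Sigma$. That complement is $f^{-1}(\C\setminus\Sigma)$, which proves the claim.

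Rotate the coordinate on $\C$ so that, for some $\varepsilon>0$, the half-strip $B=(-\varepsilon,\infty)\times(-\varepsilon,\varepsilon)$ avoids $\Sigma$. Put
\[
A=\C\setminus[0,\infty),\qquad B^\circ=(0,\infty)\times(-\varepsilon,\varepsilon).
\]
These open sets cover $\C\setminus0$, and they meet in two half-strips $B^+$ and $B^-$. So $Y^j_S$ is the homotopy pushout of the top row of the following diagram, whose vertical maps are inclusions.
\[
\begin{array}{ccccc}
f^{-1}B^\circ&\leftarrow&f^{-1}B^+\sqcup f^{-1}B^-&\to&f^{-1}A\\
\downarrow&&\downarrow&&\downarrow\\
f^{-1}B&\leftarrow&f^{-1}B\sqcup f^{-1}B&\to&Y^{j-1}_S\\
\uparrow&&\uparrow&&\|\\
f^{-1}(0)&\leftarrow&f^{-1}(0)\sqcup f^{-1}(0)&\to&Y^{j-1}_S
\end{array}
\]
The vertical maps in the first two columns are equivalences, since $f$ is trivial over $B$. So is $f^{-1}A\to Y^{j-1}_S$, since $A\cup B=\C$ and $A\cap B$ is contractible. The homotopy pushout of the bottom row is the space \eqref{handle} for $Y^{j-1}$.

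The sets $A$, $B$ and $B^\circ$ do not depend on $S$, so these equivalences are natural in $S$. For $S\notin\Delta_j$ all the spaces are taken to be empty. Hence $|Y^j|\simeq|Y^{j-1}|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{tree} and \ref{toric} give (d)$\Rightarrow$(e)$\Rightarrow$(b), and (b) implies (a) and (c). Proposition \ref{obst} gives (a)$\Rightarrow$(d) and the last assertion. Finally, (c) implies $A_3$-formality over $\F_2$, and hence (d) by Proposition \ref{obst} with $p=2$.
\end{proof}

\section{Applications and extensions}

\subsection{Configuration spaces and line arrangements}

\begin{proof}[Proof of Corollary \ref{conf}]
The configuration space is the complement of the hyperplanes $z_i=z_j$, which we label $ij$, and the hyperplane at infinity. For $n\leq3$ at most one connected flat has more than one element, so (d) holds. For $n\geq4$, the connected flats
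\[
\{12,13,23\},\qquad\{12,14,24\},\qquad\{13,14,34\}
\]
meet pairwise but have no common element. Three subtrees of a tree cannot do this.
\end{proof}

The same three flats show that the moduli spaces $\mathcal M_{0,n}$, for $n\geq5$, are formal at no prime. For configuration spaces, the weight argument of \cite{CH} removes the operations $m_i$ with $2<i\leq p$. So the obstruction appears at the first place it can.

For lines in $\PP^2$, the connected flats other than singletons and $E$ are the points lying on at least three lines. Two of them share at most one line. So (d) holds exactly when the incidence graph between these points and the lines has no cycle.

Whenever (d) holds, the main theorem of \cite{BD} shows that the integral Gysin extension of every oriented sphere bundle over $M$ splits.

\subsection{A projective threefold}

\begin{proof}[Proof of Theorem \ref{kahler}]
Let $\mathcal E$ be an elliptic curve, with distinct points $q_1,q_2,q_3$. In $\mathcal E^3$ take the disjoint curves
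\[
B_1=\{(x,0,q_1)\},\qquad B_2=\{(0,x,q_2)\},\qquad B_3=\{(x,x,q_3)\}.
\]
Let $X$ be the blow-up along them, with exceptional divisors $D_i$. As a module over $H^*(\mathcal E^3)$,
\[
H^*(X)=H^*(\mathcal E^3)\oplus\bigoplus_iH^{*-2}(B_i).
\]
So the integral cohomology is torsion-free. The group $\Gamma=H_1(X;\Z)=\Z^6$ has direct summands $N_i=H_1(B_i)$, and $N_i$ is the image of $H_1(D_i)$.

Suppose that $X$ is $A_{p+1}$-formal over $k$, with logarithm $\lambda$. Let $\chi'/\chi$ be trivial on $N_i$, and put $\delta=\lambda\chi'-\lambda\chi$. The class $[D_i]$ extends along $\chi'/\chi$, by the Gysin map of $D_i$. So $\delta\tilde z=0$ for some $\tilde z$ whose component in $H^0(B_i)\otimes R$ is a unit. The component of this equation in $H^1(B_i)\otimes R$ says that $\delta$ vanishes on $N_i$.

By Lemma \ref{respect}, $\lambda$ respects $N_1$, $N_2$ and $N_3$. But modulo $p$ we have $N_3\subseteq N_1+N_2$, while $N_3\cap N_1=N_3\cap N_2=0$. This contradicts Theorem \ref{dist}.
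\end{proof}

\subsection{Function fields}

Let $\kappa\subseteq\KK$ be as in Theorem \ref{galois}, and take $k=\F_p$. Fix a compatible system of $p$-power roots of unity. Then $H^1=\KK^\times/\KK^{\times p}$, and each $u\in\KK^\times$ has a Kummer character with values in $\Z_p$.

\begin{lemma}\label{curve}
Suppose that the Galois cochains of $\KK$ are $A_{p+1}$-formal, and let $\lambda$ be as in Proposition \ref{log}. Let $\KK_1\subset\KK$ have transcendence degree one over $\kappa$, with $\KK/\KK_1$ regular, and let $L\subseteq H^1$ be the image of $\KK_1^\times$. If $\chi'/\chi$ is inflated from the Galois group of $\KK_1$, then $\lambda\chi'-\lambda\chi\in L\otimes\m$.
\end{lemma}

\begin{proof}
The element $\delta=\lambda\chi'-\lambda\chi$ lies in $W\otimes\m$ for some finite subspace $W\subseteq H^1$. Realize $\KK/\KK_1$ by a smooth morphism $Y\to Z$ of smooth $\kappa$-varieties, such that the elements of $W$ are represented by units on $Y$.

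For $w\in W\setminus L$, Kummer theory shows that $w$ is not a $p$th power in the compositum of $\KK$ with an algebraic closure of $\KK_1$. So the cover of $Y$ obtained by adjoining $w^{1/p}$ has geometrically irreducible generic fibre over the curve $Z$. The same is then true of all but finitely many closed fibres \cite[9.7.7]{EGA}. We can therefore choose a closed point of $Z$ whose fibre $D\subset Y$ is non-empty and irreducible, and for which the kernel of $W\to H^1(\kappa(D))$ lies in $L$.

Let $z\in\KK_1$ be a uniformizer at this point, and let $v$ be the valuation of $\KK$ along $D$, so that $v(z)=1$. By Tsen's theorem $\KK_1$ has cohomological dimension one. So the class of $z$ extends along $\chi'/\chi$. Hence $\delta\tilde z=0$ for some $\tilde z\in H^1\otimes R$ reducing to $z$. The residue of this equation along $D$ is
\[
v(\tilde z)\cdot\delta|_D=0\quad\text{in }H^1(\kappa(D))\otimes R.
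\]
Since $v(\tilde z)$ is a unit of $R$, we get $\delta|_D=0$. Thus $\delta\in L\otimes\m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{galois}]
Put $n=\operatorname{trdeg}_\kappa\KK$. If $n\leq1$, the cohomology vanishes above degree one. The higher operations of a strictly unital minimal model then vanish for degree reasons, and the algebra is formal.

Let $n\geq2$, and suppose that the cochains are $A_{p+1}$-formal. Local parameters $u_1,\dots,u_n$ at a smooth closed point of a model of $\KK$ define a valuation $\nu\colon\KK^\times\to\Z^n$, trivial on $\kappa$, with $\nu(u_i)=e_i$. Let $\bar\nu\colon H^1\to\F_p^2$ be given by its first two coordinates.

For $u$ equal to $u_1$, $u_2$ or $u_1u_2$, let $\KK_u$ be the algebraic closure of $\kappa(u)$ in $\KK$. Since $du\neq0$, the extension $\KK/\KK_u$ is regular. Each value of $\nu$ on $\KK_u^\times$ has a positive multiple in $\Z\nu(u)$, and $\nu(u)$ is primitive. So $\nu(\KK_u^\times)=\Z\nu(u)$.

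A character $\chi\colon\Z^2\to1+\m$ has finite $p$-power order. Composing it with the Kummer characters of $u_1$ and $u_2$ gives a Galois character $\tilde\chi$. Then
\[
\chi\mapsto(\bar\nu\otimes1)(\lambda\tilde\chi)
\]
is a logarithm on $\Z^2$, because $\bar\nu(u_i)=e_i$ for $i=1,2$.

If $\chi'/\chi$ is trivial on $(0,1)$, $(1,0)$ or $(1,-1)$, then $\tilde\chi'/\tilde\chi$ factors through the Kummer character of $u_1$, $u_2$ or $u_1u_2$ respectively. By Lemma \ref{curve}, the difference of the two logarithms is a multiple of $e_1$, $e_2$ or $e_1+e_2$ respectively, so it vanishes on the same vector. By Lemma \ref{respect}, this logarithm respects three summands that give distinct lines in $\F_p^2$. This contradicts Theorem \ref{dist}.
\end{proof}

Taking $p=2$ in the last two proofs shows that the canonical class $[\theta]$ itself is non-zero mod $2$, both for the threefold and for these fields.

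\subsection{Extensions}

\paragraph{Jump loci.}
With full formality, the subtori to which Theorem \ref{dist} applies can be read off from twisted Betti numbers. This gives a restriction on formal spaces that has no counterpart in characteristic zero.

\begin{theorem}
Let $X$ be a connected finite complex with $\Gamma=H_1(X;\Z)$ free, and suppose that $X$ is formal over an algebraically closed field $k$ of characteristic $p$. Let $S_1,\dots,S_s$ be subtori of $T=\Hom(\Gamma,k^\times)$, each of which is an irreducible component of some locus
\[
V^i_r=\{\chi:\dim H^i(X;k_\chi)\geq r\}.
\]
Then their Lie algebras generate a distributive lattice of subspaces of $H^1(X;k)$.
\end{theorem}

\begin{proof}
Choose a minimal model with no higher operations. The proof of Proposition \ref{log} then works over complete noetherian local rings. It makes $\lambda$ an isomorphism of formal schemes from $\widehat T$ to $\widehat{H^1}$. The map $G$ is a quasi-isomorphism of finite free complexes, since it is one modulo $\m$.

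So $\lambda\times\lambda$ carries the formal germ of $\{(\chi,\chi'):\chi'/\chi\in V^i_r\}$ to that of the locus where $(H,a'-a)$ has $i$th Betti number at least $r$. The latter is defined by a homogeneous ideal, so its components are cones.

If a subtorus $S$ is a component of $V^i_r$, then $\{\chi'/\chi\in S\}$ is a smooth component of the first germ. Its image is a smooth cone, and therefore equals its tangent space $\{a'-a\in\operatorname{Lie}S\}$. By Lemma \ref{respect}, $\lambda$ respects the annihilator of $S$ in $\Gamma$. Now apply Theorem \ref{dist} and dualize.
\end{proof}

\paragraph{Simply connected spaces.}
The method depends on characters of the fundamental group. It says nothing about configurations in $\mathbb R^d$ for $d\geq3$, or about arrangements of subspaces of higher codimension.

\end{document}
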